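\documentclass[11pt,leqno]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{propalph}{Proposition}
\renewcommand{\thepropalph}{\Alph{propalph}}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\Lb}{\overline L}\newcommand{\p}{\mathfrak p}\newcommand{\PP}{\mathfrak P}
\newcommand{\ess}{\mu^{\mathrm{ess}}}\newcommand{\Fess}{\mu^{\mathrm{ess}}_{\mathrm F}}
\newcommand{\Fh}{h_{\mathrm F}}\newcommand{\MA}{\operatorname{MA}}
\newcommand{\SL}{\operatorname{SL}}

\title{The essential minimum of Faltings' height on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Zhang's inequality bounds the essential minimum of a height from below by the height of the variety. We prove a converse for Shimura varieties. On every special subvariety of $\mathcal A_g$, the two sides of the inequality for Faltings' height differ by $O_g(\log p)$, where $p$ is any good prime. For unitary ball quotients the error does not depend on the dimension, and it decays with the degree of the underlying totally real field. For quaternionic Shimura curves we obtain a formula for the essential minimum in terms of $\zeta_F'(-1)/\zeta_F(-1)$, with an explicit error that tends to zero in natural families.

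The proof represents the successive minima of integral automorphic forms by a function on the complex points of the variety. This function is almost invariant under Hecke correspondences, and their spectral gap forces it to concentrate.
\end{abstract}

\section{Introduction}

The subject of this article is the essential minimum of the stable Faltings height on Shimura varieties. Our main result is that it is close to the height of the variety, an intersection number that in many cases is known in terms of $L$-functions. For Shimura curves and ball quotients over totally real fields of large degree, the difference can be arbitrarily small.

To state the results, denote by $\Fh(A)$ the stable Faltings height of an abelian variety $A$ of dimension $g$ over $\overline\Q$. We use the metric
$\|\alpha\|^2=(2\pi)^{-g}\,|\int_{A(\C)}\alpha\wedge\overline\alpha|$
on the Hodge line bundle $\lambda$, which for $g=1$ is the normalization of \cite{BMR}. Let $X$ be an $n$-dimensional variety of moduli of polarized abelian varieties, defined over a number field $K$. Its \emph{essential minimum} and its \emph{height} are
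\[
\Fess(X)=\inf\bigl\{t:\{x\in X(\overline\Q):\Fh(x)\le t\}\text{ is Zariski dense}\bigr\},
\qquad
\Fh(X)=\frac{(\overline\lambda^{\,n+1})}{(n+1)[K:\Q](\lambda^n)} .
\]
See Section~\ref{ss:adm} for the meaning of $\Fh(X)$ when $X$ is not projective. Zhang's inequality \cite{Zha} says that $\Fess(X)\ge\Fh(X)$. The case of equality is the one in which Yuan's equidistribution theorem \cite{Yua08} applies. It occurs for canonical heights of polarized dynamical systems.

For the modular curve, Burgos Gil, Menares and Rivera-Letelier \cite{BMR} found that $\Fess=-0.74862\ldots$, whereas the height of the curve is $-1.24252\ldots$. So Zhang's inequality is strict, with a gap of about $0.4939$. Our first theorem bounds this gap on all special subvarieties of the moduli space $\mathcal A_g$ of principally polarized abelian varieties. Call a prime $p$ \emph{good} for such a subvariety if the derived group of its generic Mumford--Tate group has semisimple Zariski closure in $\operatorname{GL}_{2g,\Z_p}$. Only finitely many primes are not good.

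\begin{theo}\label{t:special}
For each $g$ there is a constant $C(g)$ such that, for every special subvariety $X\subset\mathcal A_g$ of positive dimension and every prime $p$ that is good for $X$,
\[
0\le\Fess(X)-\Fh(X)\le C(g)\log p .
\]
\end{theo}

For unitary groups the dependence on $g$ can be removed. Let $E$ be a CM field of degree $2d$, and let $\Lambda$ be an $\mathcal O_E$-lattice of rank $r$. Let $\psi\colon\Lambda\times\Lambda\to\Z$ be a nondegenerate alternating form with $\psi(ax,y)=\psi(x,\overline ay)$. The $E$-linear complex structures on $\Lambda_\R$ polarized by $\psi$ define abelian varieties of dimension $rd$. They are parametrized by a connected Shimura variety $X$. Let $\ell$ be the real rank of the unitary group of $(\Lambda,\psi)$, and assume $\ell\ge1$. The case $\ell=1$ is that of quotients of the complex ball of dimension $r-1$.

\begin{theo}\label{t:unitary}
Let $p$ be a prime not dividing the discriminant of $\psi$ and such that $E$ embeds in $\Q_p$. Then
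\[
0\le\Fess(X)-\Fh(X)\le 64\,\ell^2\,\frac{\log p}{d}.
\]
\end{theo}

Take $\psi$ unimodular and $\ell=1$. For a fixed $E$, the gap is then bounded independently of the dimension. For $E=\Q(e^{2\pi i/m})$ it is $O(\log m/\varphi(m))$ by Linnik's theorem, so it tends to zero. Heights of unitary Shimura varieties are computed in \cite{BH,Guo}.

The most explicit case is that of curves. Let $F$ be a totally real field of degree $d$. Let $\Sigma$ be a finite set of places of $F$ that contains the archimedean ones and has odd cardinality at least $3$. Let $X$ be a geometrically connected component of a quaternionic Shimura curve attached to $\Sigma$, of any level. We endow $X$ with the arithmetic Hodge bundle of Yuan and Zhang \cite[\S4.2]{YZ}, pulled back from maximal level. This is the orbifold canonical bundle, with the metric $\|d\tau\|=2\operatorname{Im}\tau$. Denote by $\ess(X)$ and $h(X)$ the corresponding absolute essential minimum and height. Yuan \cite[Theorem~1.1]{Yua22} proved that
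\begin{equation}\label{e:yuan}
h(X)=\frac1d\Biggl(-\frac{\zeta_F'(-1)}{\zeta_F(-1)}+\sum_{v\in\Sigma,\ v\nmid\infty}\frac{3Nv-1}{4(Nv-1)}\log Nv\Biggr)-\frac12 .
\end{equation}
The case $F=\Q$ is due to Kudla, Rapoport and Yang \cite{KRY}.

\begin{theo}\label{t:curves}
For every prime $\p$ of $F$ outside $\Sigma$,
\[
0\le\ess(X)-h(X)\le 52\,\frac{\log N\p}{d}.
\]
\end{theo}

\begin{coro}\label{c:values}
\begin{enumerate}
\item There is an absolute constant $C$ such that all these curves satisfy
$h(X)\le\ess(X)\le h(X)+C\log(h(X)+5)$.
\item On the Shimura curve of abelian surfaces with multiplication by a maximal order of discriminant $D>1$, the essential minimum of Faltings' height is $\frac14\log D+O(\log\log D)$.
\item If $F=\Q(\cos(2\pi/3^k))$ with $k\ge2$, and $\Sigma$ is the set of archimedean places, then
\[
0\le \ess(X)+\frac1d\,\frac{\zeta_F'(-1)}{\zeta_F(-1)}+\frac12\le\frac{58}{d}.
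\]
\end{enumerate}
\end{coro}

When the gap is small, points of nearly minimal height are nearly equidistributed for the hyperbolic measure, on average over the archimedean places. See Corollary~\ref{c:equi}.

Apart from canonical heights and toric heights \cite{BPS}, few essential minima are known. For projective $X$, Zhang's theorem on successive minima gives the upper bound $h(X)+n(h(X)-\inf h)$. In part~2 of Corollary~\ref{c:values} this leaves the essential minimum undetermined by a factor of $2$ whenever the curve contains the square of the elliptic curve with $j=0$. The upper bounds in \cite{BMR}, and the linear programming description of the essential minimum in \cite{BMQS}, concern one height on the affine line at a time. We do not know of earlier asymptotic formulas of the kind given here. Our results do not give the exact essential minimum of any single variety, and for the modular curve they are much weaker than \cite{BMR}.

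We now describe the proofs and the plan of the article. All three theorems follow from a statement that involves no Shimura varieties. In Section~\ref{s:ingredients} we define a class of \emph{admissible} metrized line bundles $\Lb$, which contains the Hodge bundles. We then consider \'etale correspondences $\pi_1,\pi_2\colon Y\to X$ that preserve $L$ and its archimedean metrics. Such a correspondence has a \emph{cost}, which measures how much it changes the metrics at the finite places. It also has a \emph{norm}, which is that of its averaging operator on the functions of mean zero on $X(\C)$.

\begin{propalph}\label{p:A}
Let $\Lb$ be admissible on a variety $X$ of dimension $n$. If there is a correspondence of cost at most $\delta$ and of norm at most $\rho$, where $0<\rho<1$, then
\[
0\le\ess(X)-h(X)\le\delta\left(3+\frac{n+1}{\log(1/\rho)}\right).
\]
\end{propalph}

In Section~\ref{s:shimura} we deduce the theorems by applying this to one Hecke correspondence. The factor $1/d$ in Theorems~\ref{t:unitary} and~\ref{t:curves} appears because a Hecke correspondence at one prime of the totally real field changes the metric only on a set of places of small total weight.

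The main ingredient of Proposition~\ref{p:A} is the following. Here $\nu$ is the probability measure on $X(\C)$ defined by the curvature of $\Lb$.

\begin{propalph}\label{p:B}
Let $\Lb$ be admissible on a variety $X$ of dimension $n$. There is a measurable function $H\colon X(\C)\to[-\infty,\ess(X)]$ with the following properties.
\begin{enumerate}
\item $\int H\,d\nu=h(X)$.
\item The function $t\mapsto\nu\{H\ge t\}^{1/n}$ is positive and concave on $(-\infty,\ess(X))$.
\item For every correspondence of cost at most $\delta$, we have $H\circ\pi_1\ge H\circ\pi_2-\delta$ almost everywhere on $Y(\C)$.
\end{enumerate}
\end{propalph}

Thus the two sides of Zhang's inequality are the essential supremum and the mean of one function. We construct it in Section~\ref{s:contact}. Its distribution is that of the concave transform of Boucksom and Chen \cite{BC}, whose maximum is the essential minimum by a theorem of Balla\"y \cite{Bal}. The idea of realizing the limit distribution of a filtration by a function on the manifold comes from the work of Ross and Witt Nystr\"om \cite{RWN} and Hisamoto \cite{His} on geodesic rays. See also Finski \cite{Fin} for Harder--Narasimhan filtrations. The new point is property~3, which turns a bound at the finite places into a constraint at an archimedean place. In Section~\ref{s:proofA} we deduce Proposition~\ref{p:A} by a concentration argument in the style of Gromov and Milman \cite{GM}.

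\section{Arakelov-theoretic and modular ingredients}\label{s:ingredients}

Throughout, $K\subset\C$ is a number field. For a place $w$ of $K$, the absolute value $|\cdot|_w$ extends the usual one of $\Q$, and $n_w=[K_w:\Q_w]/[K:\Q]$. Heights are normalized with these weights, so they do not change when $K$ is enlarged. Everything extends to $\Q$-line bundles by homogeneity.

\subsection{Admissible metrics}\label{ss:adm}

Let $X^*$ be a normal, geometrically integral, projective variety of dimension $n\ge1$ over $K$. Let $X\subset X^*$ be a smooth dense open subset and $L$ an ample line bundle on $X^*$. At the archimedean places, fix the Fubini--Study metric $\|\cdot\|_0$ defined by a family of sections generating a power of $L$. Denote its curvature by $\theta$.

A family of metrics $\Lb$ on $L|_X$ is \emph{admissible} if it satisfies the following conditions.
\begin{enumerate}
\item[(M1)] At the finite places it is induced by a relatively nef $\Q$-line bundle on a projective model of $X^*$ over $\mathcal O_K$.
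\item[(M2)] At each archimedean place it is smooth on $X$, its curvature $\omega$ is a K\"ahler form, and $\int_{X(\C)}\omega^n=(L^n)$.
\item[(M3)] Write $\|\cdot\|=\|\cdot\|_0e^{-\phi}$ at the archimedean places. Then $\phi$ tends to $-\infty$ at $X^*\setminus X$. Moreover, there are $k_0\ge1$ and a nonzero $s_0\in H^0(X^*,L^{k_0})$ such that $\|s_0\|_0e^{-N\phi}$ is bounded for each $N\ge0$.
\end{enumerate}
Condition (M3) is automatic if $X=X^*$. We have $\omega=\theta+dd^c\phi$, and we put $\nu=\omega^n/(L^n)$. Denote by $h$ the height function on $X(\overline\Q)$ and by $\ess(X)$ its essential minimum.

Choose a smooth convex function $\chi$ with $\chi(x)=0$ for $x\le-1$ and $\chi(x)=x$ for $x\ge1$. The function $\xi(x)=\chi(x)-x$ is nonincreasing, and $0\le\xi(x)\le\max(0,1-x)$. For $R\ge0$, let $\Lb_R$ be obtained by replacing the archimedean metrics of $\Lb$ with
\[
\|\cdot\|_R=\|\cdot\|\,e^{-\xi(\phi+R)}=\|\cdot\|_0\,e^{R-\chi(\phi+R)} .
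\]
This metric increases with $R$ and equals $e^R\|\cdot\|_0$ near the boundary. Its curvature is $(1-\chi')\theta+\chi'\omega+\chi''d\phi\wedge d^c\phi\ge0$. So $\Lb_R$ is a semipositive adelic line bundle on $X^*$ in the usual sense. Let $e_R$ be its essential minimum, and put
\[
h_R(X)=\frac{(\Lb_R^{\,n+1})}{(n+1)[K:\Q](L^n)},\qquad h(X)=\lim_{R\to\infty}h_R(X).
\]
The limit is nonincreasing. If $X=X^*$, then $\Lb_R=\Lb$ for large $R$. For Hodge bundles in general, this is the usual extension of the height to logarithmically singular metrics, see \cite{BF}. Both $h(X)$ and $\ess(X)$ are invariant under finite covers.

\begin{lemm}\label{l:limit}
The number $\ess(X)$ is finite, and $e_R$ decreases to $\ess(X)$.
\end{lemm}

\begin{proof}
The height function $h_R$ of $\Lb_R$ is nonincreasing in $R$ and is at least $h$. So $e_R\ge\ess(X)$.

By (M3) there is $c$ such that $g=c-\log\|s_0\|$ is nonnegative at the archimedean places. At a finite place, $-\log\|s_0\|_w$ is bounded below, and it is nonnegative for almost all $w$. Hence there is $c'$ such that, if $s_0(x)\ne0$, the average of $g$ over the conjugates of $x$ is at most $k_0h(x)+c'$. In particular $\ess(X)\ge-c'/k_0$.

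Fix $N\ge1$. By (M3), $-\phi-g/N$ is bounded above. So $\xi(\phi+R)\le g/N$ for large $R$. For such $R$ we get $h_R\le h+(k_0h+c')/N$ outside the divisor of $s_0$. Therefore $e_R\le\ess(X)+(k_0\ess(X)+c')/N$.
\end{proof}

\subsection{Correspondences}

A \emph{correspondence} of $(X,\Lb)$ consists of two finite \'etale surjective maps $\pi_1,\pi_2\colon Y\to X$ and an isomorphism $\iota\colon\pi_2^*L\to\pi_1^*L$ on $Y$ that is an isometry at all archimedean places. We allow $Y$ to be disconnected. We always take $K$ large enough for these data to be defined over $K$ and for the components of $Y$ to be geometrically connected.

The \emph{cost} is at most $\delta$ if there are numbers $\delta_w\ge0$, for $w$ finite, such that
\[
\bigl|\log\|\iota(y)\|_w\bigr|\le\delta_w\quad\text{for all }y\in Y(\overline K_w),\qquad\sum_wn_w\delta_w\le\delta .
\]
Let $\nu_Y$ be the probability measure on $Y(\C)$ proportional to $\pi_1^*\omega^n=\pi_2^*\omega^n$. Both maps send it to $\nu$. The \emph{norm} is at most $\rho$ if, for all real functions $f_1,f_2\in L^2(\nu)$ of mean zero,
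\begin{equation}\label{e:norm}
\Bigl|\int(f_1\circ\pi_1)(f_2\circ\pi_2)\,d\nu_Y\Bigr|\le\rho\,\|f_1\|_2\|f_2\|_2 .
\end{equation}

\begin{lemm}\label{l:extend}
Each component $Z$ of $Y$ has a normal projective compactification $Z^*$ with the following properties. The maps $\pi_i$ extend to finite maps $Z^*\to X^*$ with $\pi_i^{-1}(X)=Z$, and $\iota$ extends to an isomorphism on $Z^*$. In particular, $\pi_1^*\Lb$ and $\pi_2^*\Lb$ are admissible on $Z$, and $\phi\circ\pi_1-\phi\circ\pi_2$ is bounded.
\end{lemm}

\begin{proof}
Let $Z^*$ be the normalization, in the function field of $Z$, of the closure of the image of $Z$ in $X^*\times X^*$. The maps $\pi_i$ extend to $Z^*$. Since they are proper on $Z$, we have $\pi_i^{-1}(X)=Z$.

Since $\iota$ is an isometry, $\|\iota\|_0=e^{\phi\circ\pi_1-\phi\circ\pi_2}$. The function $\phi$ is bounded above, so by (M3) the rational section $\iota^N\otimes\pi_2^*s_0$ has bounded norm $\|\cdot\|_0$, for every $N$. Hence $\iota$ has no pole on $Z^*$. The same holds for $\iota^{-1}$, so $\iota$ extends to an isomorphism. Finally, $\pi_1^*L\otimes\pi_2^*L$ is ample on $Z^*$. So each $\pi_i^*L$ is ample, and $\pi_i$ is finite.
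\end{proof}

\subsection{Hodge bundles and Hecke correspondences}\label{ss:hecke}

The varieties in Theorems~\ref{t:special} and~\ref{t:unitary} have finite covers of the following form. Let $(\Lambda,\psi)$ be a lattice of rank $2g$ with a nondegenerate alternating form. Let $G$ be a simply connected semisimple group over $\Q$, with no $\Q$-simple factor that is compact over $\R$, mapping to $\operatorname{Sp}(\Lambda_\Q,\psi)$ with finite kernel. Let $\mathcal D$ be a $G(\R)$-orbit of complex structures polarized by $\psi$ that forms a connected Shimura datum. Let $U=U_pU^p\subset G(\A_f)$ be a compact open subgroup stabilizing $\Lambda$, with $U^p$ small enough for $\Gamma=G(\Q)\cap U$ to be neat. By strong approximation,
\[
X=\Gamma\backslash\mathcal D=G(\Q)\backslash\bigl(\mathcal D\times G(\A_f)/U\bigr).
\]
This variety carries an abelian scheme $A$ with fibers $(\Lambda_\R,J)/\Lambda$, for $J\in\mathcal D$. These objects, and the correspondences below, are defined over a number field.

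Suppose first that $\psi$ is unimodular. The map $X\to\mathcal A_g$ is finite. Let $X^*$ be the normalization in $X$ of the minimal compactification of $\mathcal A_g$, and let $\Lb=\overline\lambda$. A power of $\lambda$ is ample on the minimal compactification over $\Z$. The resulting metrics are those given by the semi-abelian models, and the archimedean metric has logarithmic singularities \cite[Chapter~V, \S\S2, 4]{FC}. Also, $\det\operatorname{Im}\tau$ tends to infinity at the boundary in a Siegel set. This gives (M1) and (M3). Condition (M2) follows from \cite{Mum}. So $\Lb$ is admissible, and $h=\Fh$.

For general $\psi$, apply this to $(A\times A^\vee)^4$, which is principally polarized by Zarhin's trick, and let $\Lb$ be $1/8$ of its Hodge bundle. Again $h=\Fh$, because $\Fh(A^\vee)=\Fh(A)$ \cite[\S2.1]{Ray}.

Given $\gamma_p\in G(\Q_p)$, choose $\gamma\in G(\Q)\cap\gamma_pU$. Put
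\[
Y=(\Gamma\cap\gamma\Gamma\gamma^{-1})\backslash\mathcal D,\qquad\pi_1(J)=J,\qquad\pi_2(J)=\gamma^{-1}J\gamma .
\]
The fibers of $\pi_2^*A$ are $(\Lambda_\R,J)/\gamma\Lambda$. The identity of $\Lambda_\R$ gives a quasi-isogeny $u\colon\pi_1^*A\to\pi_2^*A$ of degree one, which is an isomorphism away from $p$. It induces an isomorphism $\iota$ that is an isometry at all places not dividing $p$. For this \emph{Hecke correspondence}, the integral in \eqref{e:norm} is a matrix coefficient at $\gamma_p$ of two $U$-fixed vectors of $L^2_0(G(\Q)\backslash G(\A))$.

To compute the cost, let $v$ be an isogeny between abelian varieties over $\overline\Q_p$. Denote by $e(v)\ge0$ the valuation of the determinant of $v$ on the Lie algebras of the semi-abelian models, normalized by $\operatorname{ord}p=1$. The function $e$ extends additively to quasi-isogenies. Raynaud \cite[\S2.1]{Ray} proved that
\begin{equation}\label{e:raynaud}
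e(v)+e(v^\vee)=\operatorname{ord}(\deg v).
\end{equation}
In particular $e(u)=e((u^\vee)^{-1})$. So for both definitions of $\Lb$,
\begin{equation}\label{e:cost}
\bigl|\log\|\iota(y)\|_w\bigr|=|e(u_y)|\log p\qquad\text{for }w\mid p .
\end{equation}

\subsection{Review of the filtration by minima}\label{ss:filtration}

Fix $R$. For $k\ge1$ and $t\in\R$, let $V_k^t=V_k^t(\Lb_R)$ be the span of the nonzero sections $s\in H^0(X^*,L^k)$ with
\[
-\sum_wn_w\log\sup\|s\|_{R,w}\ge kt .
\]
These spaces decrease with $t$ and with $R$, and $V_k^t\cdot V_l^t\subset V_{k+l}^t$. By Minkowski's theorem in $K$, this filtration agrees with the filtration by successive minima, up to a shift of $kt$ that is bounded independently of $k$.

For a nonzero subspace $V\subset H^0(X^*,L^k)$, let $m(V)$ be the self-intersection of its moving part on a resolution of its base ideal. We use the following results.
\begin{enumerate}
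\item[(F1)] The supremum of the $t$ for which some $V_k^t$ is nonzero equals $e_R$ \cite[Theorem~1.2]{Bal}.
\item[(F2)] For $t<e_R$, the graded linear series $V_\bullet^t$ contains an ample series, and
\[
f_R(t):=\lim_{k\to\infty}\frac{\dim V_k^t}{\dim H^0(X^*,L^k)}=\lim_{k\to\infty}\frac{m(V_k^t)}{k^n(L^n)} .
\]
The function $f_R^{1/n}$ is concave on $(-\infty,e_R)$. See \cite[\S1]{BC}, and \cite[Theorem~3.5]{LM} for the second equality.
\item[(F3)] The probability measure on $(-\infty,e_R]$ that gives mass $f_R(t)$ to $[t,e_R]$ for each $t<e_R$ has mean $h_R(X)$. This is \cite[Theorems~1.11 and~3.1]{BC}, combined with the arithmetic Hilbert--Samuel theorem \cite{Zha}.
\end{enumerate}

\section{Essential minima of Shimura varieties}\label{s:shimura}

In this section we prove Theorems~\ref{t:special}, \ref{t:unitary} and~\ref{t:curves}, assuming Proposition~\ref{p:A}.

We use twice the following consequence of the Jacquet--Langlands correspondence and of \cite{GJ}. Let $B$ be a quaternion algebra over a number field, split at a prime $\p$ of norm $q$. Consider an infinite-dimensional representation in the $L^2$ automorphic spectrum of $B^\times$ that is unramified at $\p$. Its Satake parameters satisfy
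\begin{equation}\label{e:GJ}
|\alpha\beta|=1,\qquad q^{-1/4}\le|\alpha|\le q^{1/4}.
\end{equation}

\subsection{Special subvarieties}

\begin{proof}[Proof of Theorem~\ref{t:special}]
Let $G$ be the simply connected cover of the derived generic Mumford--Tate group. Since $p$ is good, $G$ extends to a semisimple group scheme over $\Z_p$ that acts on $\Lambda\otimes\Z_p$. Let $U_p$ be the hyperspecial group $G(\Z_p)$, and replace $X$ by the cover of Section~\ref{ss:hecke}.

Choose a maximal torus inside a Borel subgroup over $\Z_p$. Let $\eta$ be the sum of the positive coroots, which is a cocharacter defined over $\Z_p$. Put $\gamma_p=\eta(p^j)$, with $j\ge1$ to be chosen. Geometrically, $\eta$ factors through a principal $\SL_2$. So its weights on $\Lambda\otimes\Z_p$ are smaller than $2g$ in absolute value. Hence $p^{2gj}u$ and $p^{2gj}u^{-1}$ are isogenies. By \eqref{e:cost}, the cost is at most $2g^2j\log p$.

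Write $G=\prod_i\operatorname{Res}_{F_i/\Q}G_i$, with $G_i$ absolutely almost simple. The space $L^2(G(\Q)\backslash G(\A))$ is the tensor product of the corresponding spaces for the $G_i$. The Hecke operator is a product of commuting contractions, one for each $i$ and each place $v\mid p$ of $F_i$. So it suffices to bound, for each $i$, one of these operators on $L^2_0(G_i(F_i)\backslash G_i(\A_{F_i}))$.

The group $G_i$ is unramified at $v$, hence isotropic there. By property $(\tau)$ in its uniform form (\cite{Clo}, see \cite[\S4]{EMMV}), the $N$-th tensor power of this representation of $G_i(F_{i,v})$ is tempered, for an $N$ that depends only on $\dim G_i$. By \cite{CHH}, the matrix coefficients of spherical unit vectors are at most $\Xi^{1/N}$, where $\Xi$ is the Harish-Chandra function. Macdonald's formula gives $\Xi(\eta(p^j))\le c(1+j)^cp^{-j}$, with $c$ depending only on the root system. Only finitely many root systems occur for a given $g$. Thus there is $j$, depending only on $g$, for which the norm is at most $1/2$. The theorem follows from Proposition~\ref{p:A}.
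\end{proof}

\subsection{Unitary Shimura varieties}

\begin{proof}[Proof of Theorem~\ref{t:unitary}]
Let $F$ be the maximal totally real subfield of $E$, and let $G$ be the special unitary group, viewed over $\Q$. Assume that $K$ contains the conjugates of $E$. For $\sigma\colon E\to K$, let $r_\sigma$ be the multiplicity of $\sigma$ in $\operatorname{Lie}A$. Then
\[
\ell=\tfrac12\sum_\sigma\min(r_\sigma,r-r_\sigma),\qquad n=\tfrac12\sum_\sigma r_\sigma(r-r_\sigma)\le\ell(r-1).
\]

Let $\PP$ be a prime of $E$ with $E_\PP=\Q_p$. The prime $\p$ of $F$ below it splits as $\PP\overline\PP$, and $\psi$ identifies $\Lambda_{\overline\PP}$ with the dual of $\Lambda_\PP$. So the factor of $G(\Q_p)$ at $\p$ is $\SL_r(\Q_p)$, and the stabilizer of $\Lambda$ in it is $\SL_r(\Z_p)$. Let $U_p$ be the stabilizer of $\Lambda\otimes\Z_p$. Put $b=\lfloor r/2\rfloor$. Let $\gamma_p\in\SL_r(\Q_p)$ be the diagonal matrix whose first $b$ entries are $p$, whose last $b$ entries are $p^{-1}$, and whose middle entry is $1$ if $r$ is odd.

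\emph{The cost.} Fix $w\mid p$. Since $E_\PP=\Q_p$, there is exactly one embedding $\sigma=\sigma_w$ for which $w$ lies over $\PP$. The lattices $\Lambda$ and $\gamma\Lambda$ differ only at $\PP$ and $\overline\PP$. Changing one component at a time, we write $u=u_{\overline\PP}\,u_\PP$. Passing through the intersection of the two lattices, we have $u_\PP=v_2v_1^{-1}$. Here $v_1$ and $v_2$ are $\mathcal O_E$-linear isogenies of degree $p^b$ whose kernels are killed by $\PP$.

Choose $a\in\mathcal O_E$ that has valuation one at $\PP$ and is a unit at the other primes above $p$. Then $e(a)=r_\sigma$ and $e(a^\vee)=r-r_\sigma$. Since $a$ factors through $v_i$,
\[
0\le e(v_i)\le r_\sigma,\qquad0\le e(v_i^\vee)\le r-r_\sigma .
\]
By \eqref{e:raynaud}, $e(v_2)-e(v_1)=e(v_1^\vee)-e(v_2^\vee)$. Hence $|e(u_\PP)|\le\min(r_\sigma,r-r_\sigma)$. The same bound holds for $u_{\overline\PP}$, since $r_{\overline\sigma}=r-r_\sigma$. For each embedding $\sigma$, the places $w$ with $\sigma_w=\sigma$ have total weight $1/(2d)$. By \eqref{e:cost}, the cost is at most
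\[
\frac1{2d}\sum_\sigma2\min(r_\sigma,r-r_\sigma)\log p=\frac{2\ell\log p}{d}.
\]

\emph{The norm.} By strong approximation, $\SL_r(\Q_p)$ has no nonzero fixed vector in $L^2_0(G(\Q)\backslash G(\A))$. Suppose $r\ge3$. We apply Oh's bound \cite[Theorem~1.1]{Oh} to the $b$ strongly orthogonal roots $e_i-e_{r+1-i}$. It shows that the matrix coefficients at $\gamma_p$ of spherical unit vectors are at most
\[
\Xi_{\operatorname{PGL}_2}\bigl(\operatorname{diag}(p^2,1)\bigr)^b=\Bigl(\frac{3p-1}{p(p+1)}\Bigr)^b\le(5/6)^b .
\]
If $r=2$, then $G$ is the norm one group of a quaternion algebra over $F$. The spherical function with parameters $\alpha,\beta$ takes the value $(\alpha/\beta+\beta/\alpha+1-p^{-1})/(p+1)$ at $\gamma_p$. By \eqref{e:GJ} its absolute value is less than $0.9$.

In both cases the norm is at most $\rho=0.9^b$. Since $b\ge r/3$, we have $\log(1/\rho)\ge r/29$. Since $n+1\le\ell r$, Proposition~\ref{p:A} gives
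\[
\Fess(X)-\Fh(X)\le\frac{2\ell\log p}{d}(3+29\ell)\le64\,\ell^2\,\frac{\log p}{d}.\qedhere
\]
\end{proof}

\subsection{Quaternionic Shimura curves}

Denote by $X_U$ the Shimura curve over $F$ of level $U$. For small $U$ it has no elliptic points, its geometric components have genus at least $2$, and $L$ is its canonical bundle. Suppose that $U$ is maximal at a finite place $v$ and sufficiently small away from $v$. Then the minimal regular model of $X_U$ is semistable at $v$, and smooth if $v\notin\Sigma$. The metric of $\Lb$ at $v$ is given by its relative dualizing sheaf. See \cite[\S4.2]{YZ}. Since $\Lb$ is compatible with change of level, it is admissible on each geometric component.

\begin{proof}[Proof of Theorem~\ref{t:curves}]
Put $q=N\p$. We may assume that $U$ is maximal at $\p$ and sufficiently small. Let $Y_0$ be the Shimura curve obtained by replacing $U_\p$ with an Iwahori subgroup. Let $p_1\colon Y_0\to X_U$ be the projection, and put $p_2=p_1\circ W$, where $W$ is the Atkin--Lehner automorphism at $\p$. Both maps are \'etale and are local isometries of the hyperbolic metrics. So $p_1^*L$ and $p_2^*L$ are both identified with the canonical bundle of $Y_0$, isometrically at the archimedean places.

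Let $v\ne\p$ be a finite place. The identification is compatible with changes of level away from $\p$. To compare the metrics at $v$, we may therefore assume that $U$ is maximal at $v$ and small at a third place. The metric of $p_1^*\Lb$ at $v$ then comes from the dualizing sheaf of the minimal regular model of $Y_0$, which is preserved by $W$. So the two metrics agree at $v$.

At $\p$ we work over the strict henselization, on one geometric component. The curve $Y_0$ has a regular semistable model $\mathcal Y$ that is finite over the smooth model $\mathcal X$ of $X_U$. Its special fiber consists of two smooth curves $C_1$ and $C_2$, each of the same genus as $X$, meeting transversally at $s>0$ points. The map $p_1$ sends $C_1$ isomorphically onto the special fiber of $\mathcal X$. See \cite{Car,Jar}, and \cite{Buz} for $F=\Q$.

Thus $p_1$ is \'etale at the generic point of $C_1$, and $\omega_{\mathcal Y}=p_1^*\omega_{\mathcal X}(cC_2)$ for an integer $c$. Taking degrees on $C_1$ gives
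\[
2g(C_1)-2+s=2g(C_1)-2+cs,
\]
so $c=1$. The model $\mathcal Y$ is minimal, so $W$ extends to it. Hence $\p\,\omega_{\mathcal Y}\subset p_i^*\omega_{\mathcal X}\subset\omega_{\mathcal Y}$ for $i=1,2$. The comparison of $p_1^*\Lb$ and $p_2^*\Lb$ therefore has cost at most $(\log q)/d$.

Both $p_1$ and $p_2$ are bijective on geometric components. Let $Y$ be the curve of pairs $(y,y')$ in $p_1^{-1}(X)$ with $p_2(y)=p_2(y')$. Put $\pi_1(y,y')=p_1(y)$ and $\pi_2(y,y')=p_1(y')$. This is a correspondence of $X$ of cost at most $2(\log q)/d$. Its averaging operator is $T_\p^*T_\p/(q+1)^2$. By \eqref{e:GJ}, its norm is at most
\[
\Bigl(\frac{q^{3/4}+q^{1/4}}{q+1}\Bigr)^2\le\Bigl(\frac{2^{3/4}+2^{1/4}}{3}\Bigr)^2<0.916 .
\]
Since $2\bigl(3+2/\log(1/0.916)\bigr)<52$, the theorem follows from Proposition~\ref{p:A}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:values}]
Let $d_F$ be the discriminant of $F$, and put $\Delta=\bigl(d_F\prod_{v\in\Sigma,\,v\nmid\infty}Nv\bigr)^{1/d}$. The functional equation, together with $\zeta_F'(2)/\zeta_F(2)\ge d\,\zeta'(2)/\zeta(2)$, gives
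\[
-\frac1d\,\frac{\zeta_F'(-1)}{\zeta_F(-1)}\ge\frac{\log d_F}d-\frac{\zeta'(-1)}{\zeta(-1)}\ge\frac{\log d_F}d-2 .
\]
So $h(X)\ge\frac34\log\Delta-\frac52$ by \eqref{e:yuan}. Let $p_0$ be the least rational prime lying below a prime $\p\notin\Sigma$. For each prime $p<p_0$, the integer $\Delta^d$ is divisible by $p^d$. Chebyshev's estimate gives $p_0=O(1+\log\Delta)$. Since $N\p\le p_0^d$, part~1 follows.

For $F=\Q$, the Kodaira--Spencer map gives $\Fh=h-\frac12\log D$ \cite{YuaKS}. Also $\sum_{p\mid D}(\log p)/(p-1)=O(\log\log D)$. So part~2 follows from part~1 and \eqref{e:yuan}. In part~3, the field $F$ has a prime of norm $3$, and $52\log3<58$.
\end{proof}

For the next statement, let $U$ be small and let $\varepsilon=\ess(X)-h(X)$. For each real place $\sigma$ of $F$, let $\nu_\sigma$ be the hyperbolic probability measure on $X_{U,\sigma}(\C)$. Let $\nu_{x,\sigma}$ be the uniform probability measure on the conjugates over $F$ of an algebraic point $x$.

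\begin{coro}\label{c:equi}
Let $(x_i)$ be distinct points of $X_U(\overline F)$ with $h(x_i)\to\ess(X)$. Let $f_\sigma$ be smooth real functions on $X_{U,\sigma}(\C)$ with $|f_\sigma|\le1$ and $-\omega\le dd^cf_\sigma\le\omega$. Then
\[
\limsup_{i\to\infty}\Bigl|\frac1d\sum_\sigma\int f_\sigma\,d(\nu_{x_i,\sigma}-\nu_\sigma)\Bigr|\le2\sqrt\varepsilon .
\]
\end{coro}

\begin{proof}
We may assume that $\varepsilon\le1$ and that the $f_\sigma$ are invariant under complex conjugation. For $|t|\le1$, multiplying the metrics by $e^{-tf_\sigma}$ preserves semipositivity. It adds $\frac td\sum_\sigma\int f_\sigma\,d\nu_{x,\sigma}$ to the height of $x$. It adds at least $\frac td\sum_\sigma\int f_\sigma\,d\nu_\sigma-t^2/2$ to the height of the curve. Zhang's inequality for $t$ and $-t$ bounds the upper limit by $\varepsilon/t+t/2$, for $0<t\le1$. Let $t$ tend to $\sqrt\varepsilon$.
\end{proof}

\section{Contact sets and the proof of Proposition~\ref{p:B}}\label{s:contact}

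In Section~\ref{ss:contact} we attach to each linear system a subset of $X(\C)$ whose measure is its normalized moving self-intersection. In Section~\ref{ss:H} we use these sets as the superlevel sets of $H$.

\subsection{The contact set of a linear system}\label{ss:contact}

Let $V\subset H^0(X^*,L^k)$ be a nonzero subspace with basis $(s_i)$. Let $C(V)$ be the set of $z\in X(\C)$ for which there is an $\omega$-plurisubharmonic function $v$ on $X(\C)$ with
\begin{equation}\label{e:contact}
v\le0,\qquad v(z)=0,\qquad v\le\tfrac1k\log\max_i\|s_i\|+O(1).
\end{equation}
Put $C(0)=\emptyset$. The set $C(V)$ depends only on $V$ and on the metric $\|\cdot\|$ on $X(\C)$. Two properties are immediate from the definition.
\begin{enumerate}
\item[(C1)] If $V'\subset H^0(X^*,L^{jk})$ contains the $j$-th powers of the elements of $V$, then $C(V)\subset C(V')$.
\item[(C2)] If $\pi\colon Z^*\to X^*$ is one of the maps of Lemma~\ref{l:extend}, then $\pi^{-1}(C(V))\subset C(\pi^*V)$.
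\end{enumerate}

\begin{lemm}\label{l:contact}
If $m(V)>0$, then $C(V)$ is a Borel set and $\int_{C(V)}\omega^n=m(V)/k^n$.
\end{lemm}

For the proof, let $M$ be a projective resolution of $X^*_\C$ that is an isomorphism over $X$. On $M$ the form $\theta$ is smooth and semipositive, and its class is big. For a $\theta$-plurisubharmonic ($\theta$-psh) function $u$, let $\MA(u)$ be its non-pluripolar Monge--Amp\`ere measure. Its total mass is at most $(L^n)$. Let $P(u,u')$ be the largest $\theta$-psh function below $\min(u,u')$, when there is one. We use four results of pluripotential theory.
\begin{enumerate}
\item[(P1)] If $u'\le u+O(1)$, then $\int\MA(u')\le\int\MA(u)$ \cite[Theorem~1.2]{WN}.
\item[(P2)] If $\int\MA(u)+\int\MA(u')>(L^n)$, then $P=P(u,u')$ exists and
$\int\MA(P)\ge\int\MA(u)+\int\MA(u')-(L^n)$ \cite[Theorem~1.2 and \S5]{DDL21}.
\item[(P3)] For $P=P(u,u')$ we have $\MA(P)\le\mathbf 1_{\{P=u\}}\MA(u)+\mathbf 1_{\{P=u'\}}\MA(u')$ \cite[Lemma~3.7]{DDL18}.
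\item[(P4)] If $f$ is smooth on $M$ and $u\le f$, then $\mathbf 1_{\{u=f\}}\MA(u)=\mathbf 1_{\{u=f\}}(\theta+dd^cf)^n$ \cite{DT}.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{l:contact}]
The function $\phi$ extends to a $\theta$-psh function on $M$, and $\MA(\phi)=\mathbf 1_{X(\C)}\omega^n$ has mass $(L^n)$ by (M2). The function $u=\frac1{2k}\log\sum_i\|s_i\|_0^2$ is $\theta$-psh. Resolving the base ideal of $V$ shows that $\int\MA(u)=m(V)/k^n$. By (P1) and (P2), the envelope $u_c=P(u+c,\phi)$ exists for each real $c$, and
\[
\int\MA(u_c)=m(V)/k^n .
\]
The sets $C_c=\{z\in X(\C):u_c(z)=\phi(z)\}$ are closed in $X(\C)$ and increase with $c$.

If $v$ satisfies \eqref{e:contact}, then $v+\phi$ is bounded above. So it extends to a $\theta$-psh function on $M$, and this function lies below $\min(u+c,\phi)$ for some $c$. Conversely, $v=u_c-\phi$ satisfies \eqref{e:contact} at each $z\in C_c$. Hence $C(V)=\bigcup_cC_c$.

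The set $\{u_c=u+c\}$ is contained in $\{u\le\sup\phi-c\}$. So (P3) gives
\[
\frac{m(V)}{k^n}\le\int_{\{u\le\sup\phi-c\}}\MA(u)+\int_{C_c}\omega^n .
\]
The first term tends to zero as $c\to\infty$, since $\MA(u)$ gives no mass to $\{u=-\infty\}$. This proves one inequality.

For the other, apply (P4) to $u_c$ and $f=\chi(\phi+R)-R$. This function is smooth on $M$, is at least $\phi$, and equals $\phi$ on the open set $\{\phi>1-R\}$. We get
\[
\int_{C_c\cap\{\phi>1-R\}}\omega^n\le\int\MA(u_c)=\frac{m(V)}{k^n}.
\]
Now let $R$ and $c$ tend to infinity.
\end{proof}

\subsection{The function $H$}\label{ss:H}

For $R\ge0$ and $z\in X(\C)$, define
\[
H_R(z)=\sup\bigl\{t:\ z\in C\bigl(V_k^t(\Lb_R)\bigr)\text{ for some }k\ge1\bigr\}.
\]
The filtration is that of the truncated metric, but the contact sets are those of the original one.

\begin{lemm}\label{l:law}
The function $H_R$ is measurable and bounded, and $H_R\le e_R$. We have $\nu\{H_R\ge t\}=f_R(t)$ for $t<e_R$, and $\int H_R\,d\nu=h_R(X)$.
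\end{lemm}

\begin{proof}
The sets $C^t=\bigcup_kC(V_k^t)$ decrease with $t$. They are empty for $t>e_R$, by (F1). For very negative $t$, some $V_k^t$ has no base points. Then $v=0$ satisfies \eqref{e:contact}, so $C^t=X(\C)$.

Let $t<e_R$. By (C1), $C^t$ is the increasing union of the sets $C(V_{k!}^t)$. Lemma~\ref{l:contact} and (F2) give $\nu(C^t)=f_R(t)$. We have $\{H_R\ge t\}=\bigcap_{t'<t}C^{t'}$, and $f_R$ is continuous on $(-\infty,e_R)$. This gives the distribution of $H_R$. The mean is given by (F3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:B}]
The functions $H_R$ decrease with $R$. Let $H$ be their limit. By Lemmas~\ref{l:limit} and~\ref{l:law} we have $H\le\ess(X)$. Property~1 follows by monotone convergence.

For $t<\ess(X)$ we have $\nu\{H\ge t\}=\lim_Rf_R(t)$. So $\nu\{H\ge t\}^{1/n}$ is concave on $(-\infty,\ess(X))$. A nonnegative concave function on an open interval is positive everywhere as soon as it is positive somewhere. Choose $k$ with $L^k$ very ample, and put $V=s_0\cdot H^0(X^*,L^k)$. Then $m(V)>0$. By (M3), the elements of $V$ have bounded norm $\|\cdot\|$. Since $\|\cdot\|_R\le\|\cdot\|$, there is $t_0$ such that $V\subset V_{k+k_0}^{t_0}(\Lb_R)$ for all $R$. Thus $H\ge t_0$ on $C(V)$, which has positive measure. This proves property~2.

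To prove property~3, let $Z$ be a component of $Y$, with its probability measure $\nu_Z$. By Lemma~\ref{l:extend}, the construction above applies on $Z$ to $\pi_i^*\Lb$, with truncations $\pi_i^*\Lb_R$. Call the resulting functions $H_{i,R}$.

Pulling back a section does not change its supremum norms. So (C2) gives $H_{i,R}\ge H_R\circ\pi_i$. By Lemma~\ref{l:law} and the projection formula, both sides have integral $h_R(X)$ against $\nu_Z$. Hence
\begin{equation}\label{e:pullback}
H_{i,R}=H_R\circ\pi_i\quad\text{almost everywhere},\qquad i=1,2 .
\end{equation}

Let $B$ be a bound for $|\phi\circ\pi_1-\phi\circ\pi_2|$ at all archimedean places. Then $\xi(\phi\circ\pi_1+R)\ge\xi(\phi\circ\pi_2+R+B)$. So $\iota$, as a map from $\pi_2^*\Lb_{R+B}$ to $\pi_1^*\Lb_R$, has norm at most $1$ at the archimedean places. At a finite place $w$ it has norm at most $e^{\delta_w}$. It follows that
\[
\iota^{\otimes k}\bigl(V_k^t(\pi_2^*\Lb_{R+B})\bigr)\subset V_k^{t-\delta}(\pi_1^*\Lb_R).
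\]
Since $\iota$ is an isometry for the untruncated archimedean metrics, it preserves contact sets. Therefore $H_{1,R}\ge H_{2,R+B}-\delta$. Combine this with \eqref{e:pullback}, and let $R$ tend to infinity through the integers.
\end{proof}

\section{Proof of Proposition~\ref{p:A}}\label{s:proofA}

Let $H$ be given by Proposition~\ref{p:B}, and abbreviate $\ess=\ess(X)$. The lower bound holds because $h(X)=\int H\,d\nu\le\ess$. For the upper bound we may assume $\delta>0$. Put $a=\log(1/\rho)$, and for $t<\ess$ put
\[
f(t)=\nu\{H\ge t\},\qquad Q(t)=\frac{1-f(t)}{f(t)} .
\]
The function $f$ is positive, continuous and nonincreasing.

\begin{lemm}\label{l:odds}
If $t+\delta<\ess$, then $Q(t)\le\rho^2Q(t+\delta)$.
\end{lemm}

\begin{proof}
Let $S_1=\{H<t\}$ and $S_2=\{H\ge t+\delta\}$, and let $x_i=\nu(S_i)$. By property~3, the set $\pi_1^{-1}(S_1)\cap\pi_2^{-1}(S_2)$ has measure zero. Applying \eqref{e:norm} to $f_i=\mathbf 1_{S_i}-x_i$ gives
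\[
x_1x_2\le\rho\sqrt{x_1(1-x_1)\,x_2(1-x_2)} .
\]
Hence $x_1x_2\le\rho^2(1-x_1)(1-x_2)$. This is the claim, since $x_1=1-f(t)$ and $x_2=f(t+\delta)$.
\end{proof}

The lemma shows that $f(t)\to1$ as $t\to-\infty$. So the median
\[
t_*=\sup\{t<\ess:f(t)\ge\tfrac12\}
\]
is a real number. We compare it with $h(X)$ and with $\ess$.

\subsubsection*{Step 1. The mean is not far below the median.}

Let $j\ge0$ and $t<t_*-j\delta$. Then $Q(t+j\delta)\le1$, so $Q(t)\le e^{-2aj}$ by Lemma~\ref{l:odds}. That is, $1-f(t)\le1/(1+e^{2aj})$. Therefore
\begin{equation}\label{e:lower}
t_*-h(X)\le\int_{-\infty}^{t_*}\bigl(1-f(t)\bigr)\,dt\le\delta\sum_{j\ge0}\frac1{1+e^{2aj}}\le\delta\Bigl(\frac12+\frac{\log2}{2a}\Bigr).
\end{equation}

\subsubsection*{Step 2. The essential minimum is not far above the median.}

Put $j=\lceil(n+\log2)/(2a)\rceil$. We claim that
\begin{equation}\label{e:upper}
\ess-t_*\le\frac{j\delta}{1-e^{-1}} .
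\end{equation}
This is clear if $\ess\le t_*+j\delta$. Otherwise $f(t_*)=1/2$ by continuity, and Lemma~\ref{l:odds} gives $Q(t_*+j\delta)\ge e^{2aj}\ge2e^n$. Thus
\[
f(t_*+j\delta)^{1/n}\le e^{-1}f(t_*)^{1/n} .
\]
Since $f^{1/n}$ is positive and concave, every $t$ between $t_*+j\delta$ and $\ess$ satisfies
\[
0<f(t)^{1/n}\le f(t_*)^{1/n}\Bigl(1-(1-e^{-1})\frac{t-t_*}{j\delta}\Bigr).
\]
This proves \eqref{e:upper}.

Adding \eqref{e:lower} and \eqref{e:upper}, and using $1/(1-e^{-1})<1.6$, we obtain
\[
\ess-h(X)\le\delta\Bigl(2.1+\frac{0.8\,n+1.3\log2}{a}\Bigr)\le\delta\Bigl(3+\frac{n+1}{a}\Bigr).
\]
This proves Proposition~\ref{p:A}, and with it Theorems~\ref{t:special}, \ref{t:unitary} and~\ref{t:curves}. \qed

\end{document}
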